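\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,times,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tor}[1]{\|#1\|_{\mathbb{T}}}
\newcommand{\epr}{\hfill$\diamondsuit$}
\newenvironment{proof}{\par\noindent\textbf{Proof.}\quad}{\hfill$\square$\par\medskip}

\begin{document}
\title{On the Strength of Chv\'atal--Gomory Cuts for Integer Conic Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Chv\'atal--Gomory (CG) cuts for conic programs with bounded integer variables over an arbitrary regular cone. We introduce \emph{ladders}, sequences of integer inequalities that approach a given inequality in unit steps. Using a form of Dirichlet's approximation theorem that controls all scales at once, we show that short ladders always exist. This has two consequences, and both are new already for linear programs.

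First, every compact convex subset of $[0,1]^n$ has CG rank at most $22n^2+O(n\log n)$. This removes the logarithm from the $O(n^2\log n)$ bound of Eisenbrand and Schulz and matches the lower bound of Rothvo{\ss} and Sanit\`a. The worst-case rank in the unit cube is therefore $\Theta(n^2)$.

Second, for binary programs, CG cuts alone simulate split cuts with polynomial overhead, and they simulate branch-and-cut over arbitrary split disjunctions with quasi-polynomial overhead. In particular, Cutting Planes quasi-polynomially simulates Stabbing Planes with no restriction on the coefficients, which answers a question of Fleming et al. The simulations extend to integer variables of polynomially bounded range. We show that they fail when the range is exponential.
\end{abstract}

\section{Introduction}

Consider a \emph{mixed integer conic program} (MICP) with bounded variables,
\[
\min\left\{\ip{c}{x}+\ip{g}{y}:~ Ax+Gy-h\in\cK,~ (x,y)\in P,~ x\in\Z^n\right\}. \eqno{(MICP)}
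\]
Here $\cK$ is a \emph{regular} cone in a Euclidean space, meaning that it is closed, convex and pointed and has nonempty interior. The set $P\subseteq[0,U]^n\times\bR^q$ is a polytope, and $U$ is a positive integer. The nonnegative orthant gives mixed integer linear programs. The Lorentz and positive semidefinite cones give their second-order and semidefinite counterparts. We call the program \emph{binary} when $U=1$.

Three general tools are available for such programs. The simplest is the rounding procedure of Gomory \cite{Gomory} and Chv\'atal \cite{Chvatal}, which \c{C}ezik and Iyengar \cite{CI} carried over to regular cones (see also \cite{DDV,SD}). The second is disjunctive cuts, including lift-and-project and split cuts \cite{BCC,CKS,KKY,SM}. The third is branching. K{\i}l{\i}n\c{c}-Karzan \cite{KK} pointed out how little was known about the strength of cuts for MICPs, and developed the theory of $\cK$-minimal inequalities for disjunctive conic sets. That theory identifies the undominated inequalities for a given set. It leaves open what it costs to reach them. How many rounds of cuts are needed to obtain all of them? How much is saved by using disjunctive cuts or branching in place of rounding? To the best of our knowledge, neither question had been settled even for binary linear programs.

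The first question concerns the \emph{CG rank}. For polytopes in $[0,1]^n$, Bockmayr, Eisenbrand, Hartmann and Schulz \cite{BEHS} proved that $O(n^3\log n)$ rounds suffice. Eisenbrand and Schulz \cite{ES} lowered this to $O(n^2\log n)$. After the linear lower bounds in \cite{CCH,ES,PS}, Rothvo{\ss} and Sanit\`a \cite{RS} constructed polytopes of rank $\Omega(n^2)$. This left a gap of a logarithmic factor.

The second question has been studied in both integer programming \cite{BCDJ} and proof complexity. In the latter, derivations by CG cuts form the system Cutting Planes \cite{CCT}, and branching on arbitrary split disjunctions is called Stabbing Planes \cite{SP}. Dadush and Tiwari \cite{DT} converted enumerative branching proofs into CG proofs. Fleming et al.\ \cite{FGI} then showed that a Stabbing Planes proof of size $s$, with coefficients at most $W$ in absolute value, yields a Cutting Planes proof of size $s(nW)^{O(\log s)}$. This bound is exponential in the encoding length of the coefficients, and they asked whether an efficient simulation exists in general. Lower bounds for split cuts \cite{Dash} and for general branching \cite{GP} were obtained by separate extensions of the interpolation method of \cite{Pudlak}, which do not provide simulations.

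In this paper we address both questions for all regular cones. We prove that the worst-case CG rank of a binary conic program is $\Theta(n^2)$ (Theorem \ref{thm:rank} and Proposition \ref{prop:ball}). We also prove that a branching proof with $s$ leaves can be replaced by fewer than
\[
(L+1)^{\log_2 s}\quad\mbox{CG cuts, where}\quad L=O(Un^2+\log W)
\]
(Theorem \ref{thm:branch}). A split cut with coefficients at most $W$ can be replaced by $2L$ CG cuts (Corollary \ref{cor:split}).

Our proofs build on several earlier ideas. Lifting cuts from a face goes back to \cite{Chvatal,Schrijver}, and it was applied to proof lengths in \cite{CCT,DT}. Scaling the normal vector and inducting over the faces of the cube are from \cite{BEHS,ES}. Recursing on the smaller subtree of a branching proof is from \cite{FGI}. Simultaneous Diophantine approximation was linked to the CG rank in \cite{RS}, where it gives the lower bound.

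We add two ingredients. The first is a version of Dirichlet's theorem which bounds the \emph{sum} of the approximation errors over all scales. The second is a choice of right hand sides for the scaled inequalities under which every face that has to be removed lies in the halfspace being excluded.

\subsection{Preliminaries and Notation}

Throughout, $X:=[0,U]^n$, the $i$th unit vector is $e^i$, and $\cK^*$ is the dual cone of $\cK$. For $z\in\bR^n$ we put
\[
\tor{z}:=\min\{\|z-w\|_\infty:~w\in\Z^n\}\le 1/2 .
\]
An \emph{integer inequality} is an inequality $\ip{a}{x}\le b$ with $a\in\Z^n$ and $b\in\Z$. We abbreviate it by $(a;b)$. The letter $W$ always denotes a positive integer that bounds the absolute values of the entries of the vectors $a$ under discussion. Right hand sides are never restricted.

Let $Q\subseteq\bR^n$ be compact. An integer inequality $(a;b)$ is a \emph{CG cut} for $Q$ if
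\[
\ip{a}{x}<b+1\quad\mbox{for all }x\in Q .
\]
Such a cut holds at every integer point of $Q$, and it is also a CG cut for every compact subset of $Q$.

\subsection{Motivation and Connections to MICPs}

We apply these notions to the projection of the continuous relaxation of (MICP),
\begin{equation}\label{eq:C}
C:=\{x:~ Ax+Gy-h\in\cK \mbox{ and } (x,y)\in P \mbox{ for some }y\}.
\end{equation}
This is a compact convex subset of $X$. When continuous variables are present, its CG cuts are the conic analogue of the projected cuts of \cite{BCDFL}. The next observation shows that each of them is obtained by aggregating the conic constraint once and rounding, as in \cite{CI}. No constraint qualification is needed.

\begin{proposition}\label{prop:conic}
An integer inequality $(a;b)$ is a CG cut for $C$ if and only if there is $\lambda\in\cK^*$ such that $\ip{a}{x}<b+1$ holds on the polytope $\{(x,y)\in P:\ip{\lambda}{Ax+Gy-h}\ge0\}$.
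\end{proposition}
\begin{proof}
The polytope contains the continuous relaxation, so the condition is sufficient. Conversely, let $(a;b)$ be a CG cut for $C$, and put $P_1:=\{(x,y)\in P:\ip{a}{x}\ge b+1\}$. If $P_1$ is empty, take $\lambda=0$. Otherwise the image of $P_1$ under $(x,y)\mapsto Ax+Gy-h$ is compact, convex and disjoint from $\cK$. Strict separation gives $\lambda\in\cK^*$ with $\ip{\lambda}{Ax+Gy-h}<0$ on $P_1$.
\end{proof}

Cuts that have already been added can be included in $P$, so the proposition applies at every step of a cutting plane method. From now on we work with compact subsets of $X$, and the cone plays no further role in the upper bounds.

\begin{example}\label{ex:split}
For $\pi\in\Z^n$ and $\pi_0\in\Z$, a \emph{split cut} for $Q$ is an inequality that holds on
\[
\{x\in Q:\ip{\pi}{x}\le\pi_0\}\cup\{x\in Q:\ip{\pi}{x}\ge\pi_0+1\}.
\]
For conic $Q$ this union is the basic example of a disjunctive conic set in \cite{KK}. We consider split cuts with rational data, and we scale them to be integer inequalities. Lift-and-project cuts are the case $\pi=e^i$. \epr
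\end{example}

\subsection{Measures of Strength and Our Goal}\label{sec:measures}

The \emph{CG closure} $Q'$ of a compact set $Q$ consists of the points of $Q$ that satisfy all CG cuts for $Q$. We put $Q^{(0)}:=Q$ and $Q^{(k+1)}:=(Q^{(k)})'$. These sets are compact, and $Q_1\subseteq Q_2$ implies $Q_1^{(k)}\subseteq Q_2^{(k)}$. For convex $Q$, the \emph{CG rank} is the least $k$ with $Q^{(k)}=\conv(Q\cap\Z^n)$.

The rank counts rounds. To count individual cuts, we call $(a^1;b_1),\ldots,(a^m;b_m)$ a \emph{CG derivation} from $Q$ of \emph{length} $m$ if each $(a^t;b_t)$ is a CG cut for $Q_{t-1}$, where
\[
Q_0:=Q,\qquad Q_t:=\{x\in Q_{t-1}:\ip{a^t}{x}\le b_t\}.
\]
It \emph{derives} every inequality that holds on $Q_m$. It is a \emph{CG refutation} of $Q$ if $Q_m=\emptyset$. A CG refutation of $Q$ is also one of every compact subset of $Q$.

A \emph{branching tree} is a finite binary tree in which each internal node carries an integer inequality $(a;b)$. The two edges leaving that node carry the constraints $\ip{a}{x}\le b$ and $\ip{a}{x}\ge b+1$. The \emph{leaf sets} of $Q$ are obtained by intersecting $Q$ with the constraints along the path to each leaf. The tree \emph{refutes} $Q$ if all leaf sets are empty.

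\begin{example}\label{ex:bc}
Suppose that branch-and-bound shows the optimal value of (MICP) to exceed $\zeta$. Add the constraint $\ip{c}{x}+\ip{g}{y}\le\zeta$ to $P$. The search tree then refutes the set $C$ in \eqref{eq:C}.

Cuts in the integer variables fit into the same model. To add a CG cut $(a;b)$, branch on it; the side $\ip{a}{x}\ge b+1$ is empty. To add a split cut $(a;b)$, branch on it, and on the side $\ip{a}{x}\ge b+1$ branch on $(\pi;\pi_0)$; both children are empty. Thus a branch-and-cut proof with $s$ leaves and $m$ such cuts gives a branching tree with at most $s+2m$ leaves. \epr
\end{example}

Our goal is to determine the largest possible rank when $U=1$, and to bound the length of CG derivations in terms of the size of branching trees.

\subsection{Outline}

In section \ref{sec:ladders} we define ladders and construct short ones. In section \ref{sec:rank} we use them to determine the worst-case rank of binary conic sets. In section \ref{sec:branch} we prove a deduction theorem for CG cuts, derive the simulations from it, and show that the dependence on $U$ cannot be made logarithmic. We close with some open questions.

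\section{Ladders}\label{sec:ladders}

\begin{definition}\label{def:ladder}
A \emph{ladder} of length $L\ge0$ for an integer inequality $(a;b)$ is a sequence of integer inequalities $(a^1;b_1),\ldots,(a^L;b_L)$, called \emph{rungs}, with the following properties. Put $X_0:=X$ and $X_r:=\{x\in X:\ip{a^r}{x}\le b_r\}$.
\begin{itemize}
\item[\textbf{(L.1)}] For $r=1,\ldots,L$, every $x\in X_{r-1}$ satisfies $\ip{a^r}{x}\le b_r+1$.
\item[\textbf{(L.2)}] For $r=1,\ldots,L$, every $x\in X$ with $\ip{a^r}{x}\ge b_r+1$ satisfies $\ip{a}{x}\ge b+1$.
\item[\textbf{(L.3)}] Every $x\in X_L$ satisfies $\ip{a}{x}\le b$.
\end{itemize}
\end{definition}

Condition \textbf{(L.1)} says that each rung is within one unit of being implied by its predecessor. Condition \textbf{(L.2)} says that a point violating a rung by a full unit also violates $(a;b)$ by a full unit. All three conditions concern real points of $X$, and none of them refers to a feasible set.

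If $b<\min_{x\in X}\ip{a}{x}$, then $\ip{a}{x}\ge b+1$ on $X$, because the minimum is an integer. In that case the single rung $(0;-1)$ is a ladder. In the constructions below we may therefore assume
\begin{equation}\label{eq:nondeg}
b\ \ge\ \min_{x\in X}\ip{a}{x}.
\end{equation}
Our first construction truncates binary expansions, as in \cite{BEHS,ES}.

\begin{proposition}\label{prop:binary}
If $\|a\|_\infty\le W$, then $(a;b)$ has a ladder of length at most $Un(1+\log_2W)$.
\end{proposition}
\begin{proof}
Replacing $x_i$ by $U-x_i$ preserves $X$ and the class of integer inequalities. So we may assume $a\ge0$, and then $b\ge0$ by \eqref{eq:nondeg}. Put $J:=\lfloor\log_2W\rfloor+1$, $c^j:=\lfloor a/2^j\rfloor$ and $\gamma_j:=\lfloor b/2^j\rfloor$. For $j=J-1,\ldots,0$ in turn, list the rungs $(c^j;\gamma_j+k)$ for $k=Un-1,\ldots,0$. There are $UnJ$ rungs and the last one is $(a;b)$, so \textbf{(L.3)} holds.

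Since $c^J=0$, the inequality $(c^J;\gamma_J)$ holds on $X$. The vector $c^j-2c^{j+1}$ has entries $0$ and $1$. Hence $\ip{c^{j+1}}{x}\le\gamma_{j+1}$ and $x\in X$ imply
\[
\ip{c^j}{x}\le2\gamma_{j+1}+Un\le\gamma_j+Un .
\]
This gives \textbf{(L.1)} for the first rung with normal $c^j$, and it is clear for the others. Finally, if $x\in X$ and $\ip{c^j}{x}\ge\gamma_j+1$, then $\ip{a}{x}\ge2^j\ip{c^j}{x}\ge2^j(\gamma_j+1)\ge b+1$. This is \textbf{(L.2)}.
\end{proof}

Facets of $0/1$ polytopes can have coefficients with order $n\log n$ bits. For these, Proposition \ref{prop:binary} gives length $O(n^2\log n)$. The loss comes from rounding at the prescribed scales $2^{-j}$, where each entry may have a constant error. We will instead choose the scales according to $a$.

\subsection{Simultaneous Approximation at All Scales}

Dirichlet's theorem provides one multiple of a vector that is close to $\Z^n$, but gives little control over where that multiple lies. We need a good multiple in every interval $[3^j,3^{j+1}]$. A particular interval may contain none. The next lemma shows that few intervals can be bad.

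\begin{lemma}\label{lem:dirichlet}
Let $\theta\in\bR^n$, and for $j\in\Z$ put
\[
\delta_j:=\min\left\{\tor{t\theta}:~3^j\le t\le3^{j+1}\right\}.
\]
For every $\delta\in(0,1/2]$, at most $n\log_2(1/\delta)$ indices $j$ satisfy $\delta_j\ge\delta$. Consequently,
\[
\sum_{j\in\Z}\delta_j\ \le\ \frac n2+\frac{n}{2\ln2}\ <\ \frac{11}{9}\,n .
\]
\end{lemma}
\begin{proof}
Let $J$ be a set of $m$ indices with $\delta_j\ge\delta$. For $I\subseteq J$ put $t_I:=\sum_{j\in I}2\cdot3^j$. Let $I\ne I'$, and let $k$ be the largest index in their symmetric difference. Since $\sum_{j<k}2\cdot3^j=3^k$, we have
\[
3^k=2\cdot3^k-3^k\ \le\ |t_I-t_{I'}|\ \le\ 2\cdot3^k+3^k=3^{k+1}.
\]
Therefore $\tor{t_I\theta-t_{I'}\theta}\ge\delta_k\ge\delta$. It follows that the $2^m$ open cubes of side $\delta$ centered at the points $t_I\theta$ have disjoint images in the torus $\bR^n/\Z^n$. Each image has volume $\delta^n$, so $2^m\delta^n\le1$. This proves the first assertion.

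Arrange any finitely many of the $\delta_j$ in nonincreasing order. By what we have just shown, the $m$th one is at most $\min\{1/2,\,2^{-m/n}\}$. Their sum is thus at most
\[
\frac n2+\sum_{m>n}2^{-m/n}=\frac n2+\frac{1}{2(2^{1/n}-1)}\le\frac n2+\frac n{2\ln2}.
\]
\end{proof}

\subsection{Existence of Short Ladders}

\begin{theorem}\label{thm:ladder}
If $\|a\|_\infty\le W$, then $(a;b)$ has a ladder of length at most
\begin{equation}\label{eq:LW}
L_W:=\left\lfloor\min\left\{Un(1+\log_2W),~~11Un^2+2\log_3W+6\right\}\right\rfloor .
\end{equation}
\end{theorem}
\begin{proof}
The first bound is Proposition \ref{prop:binary}. For the second, assume \eqref{eq:nondeg} and put $N:=\lceil\log_3W\rceil+2$. For $j=1,\ldots,N$, let $t_j$ minimize $\tor{ta}$ over $t\in[3^{j-1-N},3^{j-N}]$, and let $\epsilon_j:=\tor{t_ja}$. Put $t_{N+1}:=1$. Then
\begin{equation}\label{eq:scales}
t_{j+1}\le9t_j\quad(1\le j\le N),\qquad\sum_{j=1}^N\epsilon_j\le\frac{11}9\,n,
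\end{equation}
where the second inequality is Lemma \ref{lem:dirichlet}.

For $j=1,\ldots,N+1$, let $c^j\in\Z^n$ be obtained by rounding each entry of $t_ja$ to a nearest integer. Put
\[
z^j:=c^j-t_ja,\qquad M_j:=\max_{x\in X}\ip{z^j}{x},\qquad\gamma_j:=\lceil t_j(b+1)+M_j\rceil-1 .
\]
Then $(c^{N+1};\gamma_{N+1})=(a;b)$. Also $\|t_1a\|_\infty\le1/3$, so $c^1=0$. By \eqref{eq:nondeg},
\[
t_1(b+1)+M_1=t_1\Big(b+1-\min_{x\in X}\ip{a}{x}\Big)>0 .
\]
Thus $\gamma_1\ge0$, and $(c^1;\gamma_1)$ holds on $X$.

For $j=1,\ldots,N$ in turn, list the block of rungs
\[
(c^{j+1};\gamma_{j+1}+k),\qquad k=\lceil9Un\epsilon_j\rceil,\ldots,1,0 .
\]
The last rung is $(a;b)$, which gives \textbf{(L.3)}. To check the other two conditions we use the identity
\begin{equation}\label{eq:identity}
t_j\big(\ip{a}{x}-b-1\big)=\ip{c^j}{x}-\ip{z^j}{x}-t_j(b+1)
\end{equation}
together with
\begin{equation}\label{eq:gamma}
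\gamma_j<t_j(b+1)+M_j\le\gamma_j+1 .
\end{equation}

If $x\in X$ and $\ip{c^j}{x}\ge\gamma_j+1$, then the right hand side of \eqref{eq:identity} is at least $M_j-\ip{z^j}{x}\ge0$. Hence $\ip{a}{x}\ge b+1$. This proves \textbf{(L.2)} for all rungs, since increasing the right hand side of a rung only strengthens the hypothesis.

Within a block, \textbf{(L.1)} is immediate. For the first rung of block $j$, it suffices to consider $x\in X$ with $\ip{c^j}{x}\le\gamma_j$. By \eqref{eq:identity} and \eqref{eq:gamma},
\[
t_j\big(\ip{a}{x}-b-1\big)\le M_j-\ip{z^j}{x}\le U\|z^j\|_1\le Un\epsilon_j .
\]
Now apply \eqref{eq:identity} and \eqref{eq:gamma} with index $j+1$, and use \eqref{eq:scales}:
\[
\ip{c^{j+1}}{x}=t_{j+1}\big(\ip{a}{x}-b-1\big)+\ip{z^{j+1}}{x}+t_{j+1}(b+1)\le9Un\epsilon_j+\gamma_{j+1}+1 .
\]
This is \textbf{(L.1)}. Finally, the number of rungs is at most
\[
\sum_{j=1}^N(9Un\epsilon_j+2)\le11Un^2+2N\le11Un^2+2\log_3W+6 .
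\]
\end{proof}

\section{The Rank of Binary Conic Sets}\label{sec:rank}

We start with the standard fact that cuts can be lifted from a face \cite{Chvatal,Schrijver}. We include the short proof of the version we need.

\begin{lemma}\label{lem:lift}
Let $Q$ be compact, and let $\ell$ be an affine function with integer coefficients that is nonnegative on $Q$. Put $H:=\{x:\ell(x)=0\}$.
\begin{itemize}
\item[(i)] If $(a;b)$ is a CG cut for $Q\cap H$, then $\ip{a}{x}-M\ell(x)\le b$ is a CG cut for $Q$ for some integer $M\ge0$. In particular, $(a;b)$ holds on $Q'\cap H$.
\item[(ii)] If $Q\cap H$ has a CG refutation of length $m$, then there is a CG derivation from $Q$ of length $m$ whose final set is disjoint from $H$.
\end{itemize}
\end{lemma}
\begin{proof}
The function $\ell$ is positive on the compact set $\{x\in Q:\ip{a}{x}\ge b+1\}$. So for a large integer $M$ we have $\ip{a}{x}-M\ell(x)<b+1$ on this set. The same inequality is obvious on the rest of $Q$. The lifted cut agrees with $(a;b)$ on $H$, which proves (i).

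For (ii), lift the cuts of the refutation one at a time. After $t$ steps the current set is a subset of $Q$, so $\ell$ is still nonnegative on it. Its intersection with $H$ is the $t$th set of the refutation, so (i) applies to the next cut.
\end{proof}

In the rest of this section $U=1$. Every face $F$ of $[0,1]^n$ is the set of zeros in the cube of an affine function with integer coefficients that is nonnegative on the cube. For compact $Q\subseteq[0,1]^n$ and an integer inequality $(a;b)$, Lemma \ref{lem:lift}(i) therefore gives
\begin{equation}\label{eq:face}
\ip{a}{x}<b+1\mbox{ on }Q\cap F\quad\Longrightarrow\quad\ip{a}{x}\le b\mbox{ on }Q'\cap F .
\end{equation}

The next proposition inducts over faces, as in \cite{ES}. We run one induction over faces and rungs together, so that the dimension is paid for only once and not at every scale.

\begin{proposition}\label{prop:depth}
Let $C\subseteq[0,1]^n$ be compact, and let $(a;b)$ be an integer inequality that holds on $C\cap\Z^n$. If $(a;b)$ has a ladder of length $L$, then it holds on $C^{(n+2L-1)}$.
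\end{proposition}
\begin{proof}
If $L=0$, then $(a;b)$ holds on the whole cube. Let $L\ge1$. We prove the following statement for $0\le d\le n$ and $1\le r\le L$, by induction on $d+r$:
\begin{equation}\label{eq:claim}
\ip{a^r}{x}<b_r+1\quad\mbox{on }C^{(d+2r-2)}\cap F,\mbox{ for every $d$-dimensional face $F$ of the cube.}
\end{equation}
By \eqref{eq:face}, statement \eqref{eq:claim} implies
\begin{equation}\label{eq:claim2}
\ip{a^r}{x}\le b_r\quad\mbox{on }C^{(d+2r-1)}\cap F .
\end{equation}
For $d=n$ and $r=L$, this and \textbf{(L.3)} prove the proposition.

If $d=0$, then $C\cap F$ is empty or consists of one integer point. Such a point satisfies $(a;b)$, so \eqref{eq:claim} follows from \textbf{(L.2)}.

Let $d\ge1$, and put $k:=d+2r-3\ge0$ and $Q:=C^{(k)}\cap F$. We have $Q\subseteq X_{r-1}$. This is trivial for $r=1$, and for $r\ge2$ it is \eqref{eq:claim2} for the pair $(d,r-1)$. So \textbf{(L.1)} gives
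\[
\ip{a^r}{x}\le b_r+1\quad\mbox{on }Q .
\]
Choose a coordinate $i$ that is not constant on $F$. By \eqref{eq:claim} for the pair $(d-1,r)$, the last inequality is strict at every point of $Q$ with $x_i\in\{0,1\}$. It follows that
\[
\ip{a^r}{x}+x_i<b_r+2\quad\mbox{and}\quad\ip{a^r}{x}-x_i<b_r+1\quad\mbox{on }Q .
\]
By \eqref{eq:face}, every $x\in C^{(k+1)}\cap F$ satisfies $\ip{a^r}{x}+x_i\le b_r+1$ and $\ip{a^r}{x}-x_i\le b_r$. Averaging these gives $\ip{a^r}{x}\le b_r+1/2$. Since $k+1=d+2r-2$, this proves \eqref{eq:claim}.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{thm:rank}
Every compact convex set $C\subseteq[0,1]^n$ has CG rank at most
\[
22n^2+4n\log_3n+n+11 .
\]
\end{theorem}
\begin{proof}
Let $S:=C\cap\Z^n$. We first recall why $\conv(S)$ is the solution set of integer inequalities $(a;b)$ with $\|a\|_\infty\le n^n$. If $S$ is empty, take $(0;-1)$. Otherwise choose unit vectors that extend a basis of the direction space of $\conv(S)$ to a basis of $\bR^n$. The affine hull of $S$ is the intersection of the hyperplanes spanned by it and all but one of the chosen vectors. Each facet of $\conv(S)$ is cut out by the hyperplane spanned by that facet and all the chosen vectors. Each of these hyperplanes passes through a $0/1$ point and is parallel to $n-1$ linearly independent vectors with entries in $\{0,\pm1\}$. By Cramer's rule, it has an integer normal with entries at most $(n-1)!\le n^n$ in absolute value.

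By Theorem \ref{thm:ladder}, each of these inequalities has a ladder of length at most $11n^2+2n\log_3n+6$. Proposition \ref{prop:depth} now shows that $C^{(k)}\subseteq\conv(S)$ once $k$ reaches the integer part of the stated bound. The reverse inclusion holds because $C^{(k)}$ is convex and contains $S$.
\end{proof}

\begin{remark}
For a binary conic program without continuous variables, Theorem \ref{thm:rank} and Proposition \ref{prop:conic} show that $O(n^2)$ rounds of the cuts of \cite{CI} imply all valid inequalities, and so all the $\cK$-minimal ones of \cite{KK}. The bound does not depend on the cone or on the data. If continuous variables are present, the same is true for all valid inequalities in $x$. For a single valid integer inequality with $\|a\|_\infty\le W$, Propositions \ref{prop:binary} and \ref{prop:depth} also give the bound $3n+2n\log_2W$. \epr
\end{remark}

\subsection{Tightness for the Lorentz Cone}

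Rothvo{\ss} and Sanit\`a \cite{RS} proved that there are polytopes of CG rank $\Omega(n^2)$ of the form
\[
P_n=\conv\big(\{x\in\{0,1\}^n:\ip{w}{x}\le w_0\}\cup\{x^*\}\big),
\]
where $w$ and $w_0$ are rational and $x^*$ is a nonintegral point of $[0,1]^n$. Thus Theorem \ref{thm:rank} is optimal up to the constant factor. Their result also shows that one conic constraint is enough to force the worst case.

\begin{proposition}\label{prop:ball}
There are Euclidean balls whose intersections with $[0,1]^n$ have CG rank $\Theta(n^2)$.
\end{proposition}
\begin{proof}
For rational $\epsilon>0$, let
\[
D:=\Big\{x\in[0,1]^n:~\sum_{i=1}^nx_i(1-x_i)\ge\epsilon\,(\ip{w}{x}-w_0)\Big\}.
\]
This is the intersection of the cube with a ball, and it has the same integer points as $P_n$. For small $\epsilon$ it contains $x^*$, because $x^*$ is not integral. Then $P_n\subseteq D$, so $P_n^{(k)}\subseteq D^{(k)}$ for all $k$. Hence the rank of $D$ is at least that of $P_n$. The upper bound is Theorem \ref{thm:rank}.
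\end{proof}

\section{Relations to Disjunctive Cuts and Branching}\label{sec:branch}

We return to an arbitrary bound $U$, with $L_W$ as in \eqref{eq:LW}. A branching proof can assume an inequality, reach a contradiction, and conclude the opposite inequality. A CG derivation has no such rule. The following deduction theorem shows that the rule can be imitated at a cost that depends only logarithmically on the coefficients.

\begin{theorem}\label{thm:deduction}
Let $Q\subseteq X$ be compact, and let $(a;b)$ be an integer inequality with $\|a\|_\infty\le W$. Suppose that $\{x\in Q:\ip{a}{x}\ge b+1\}$ has a CG refutation of length $m$. Then $(a;b)$ has a CG derivation from $Q$ of length at most $L_W(m+1)$.
\end{theorem}
\begin{proof}
Take a ladder for $(a;b)$ of length $L\le L_W$. We show by induction on $r$ that at most $r(m+1)$ cuts lead from $Q$ to a subset of $Q\cap X_r$. By \textbf{(L.3)}, the case $r=L$ proves the theorem. The case $r=0$ is trivial.

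Suppose that we have reached $R\subseteq Q\cap X_{r-1}$, and put $\ell(x):=b_r+1-\ip{a^r}{x}$. By \textbf{(L.1)}, $\ell$ is nonnegative on $R$. By \textbf{(L.2)},
\[
\{x\in R:\ell(x)=0\}\subseteq\{x\in Q:\ip{a}{x}\ge b+1\},
\]
so the set on the left has a CG refutation of length $m$. By Lemma \ref{lem:lift}(ii), $m$ cuts lead from $R$ to a set on which $\ell>0$. The rung $(a^r;b_r)$ is a CG cut for that set. Adding it completes the step.
\end{proof}

\begin{corollary}\label{cor:split}
Let $Q\subseteq X$ be compact. Every split cut $(a;b)$ for $Q$ with $\|a\|_\infty\le W$ has a CG derivation from $Q$ of length at most $2L_W$. Consequently, a derivation by $m$ successive split cuts with this bound can be replaced by a CG derivation of length at most $2L_Wm$.
\end{corollary}
\begin{proof}
In the notation of Example \ref{ex:split}, we have $\pi_0<\ip{\pi}{x}<\pi_0+1$ on $\{x\in Q:\ip{a}{x}\ge b+1\}$. So the single CG cut $(\pi;\pi_0)$ refutes this set, and Theorem \ref{thm:deduction} applies with $m=1$. The second assertion follows because a split cut for a set is also a split cut for each of its subsets.
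\end{proof}

The bound does not depend on the disjunction. It applies in particular to the undominated rational cuts of a split disjunction on any cone. Applying Theorem \ref{thm:deduction} recursively gives our second main result.

\begin{theorem}\label{thm:branch}
Let $Q\subseteq X$ be compact. Let $T$ be a branching tree with $s$ leaves, all of whose inequalities have coefficients at most $W$ in absolute value.
\begin{itemize}
\item[(i)] If $T$ refutes $Q$, then $Q$ has a CG refutation of length at most $(L_W+1)^{\log_2s}-1$.
\item[(ii)] If an integer inequality $(c;\gamma)$ with $\|c\|_\infty\le W$ holds on all leaf sets of $Q$, then it has a CG derivation from $Q$ of length at most $L_W(L_W+1)^{\log_2s}$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $p:=\log_2(L_W+1)\ge1$, so that $(L_W+1)^{\log_2s}=s^p$. We prove (i) for all $Q$ by induction on $s$. If $s=1$, then $Q$ is empty and no cut is needed.

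Otherwise, let the root carry $(a;b)$, and let its subtrees have $s_1\le s_2$ leaves. Replacing $(a;b)$ by $(-a;-b-1)$ exchanges the two sides. So we may assume that the subtree with $s_1$ leaves refutes $\{x\in Q:\ip{a}{x}\ge b+1\}$. By induction, this set has a CG refutation of length at most $s_1^p-1$. By Theorem \ref{thm:deduction}, at most $L_Ws_1^p$ cuts lead from $Q$ to a compact subset of $\{x\in Q:\ip{a}{x}\le b\}$. The other subtree refutes this subset, so by induction at most $s_2^p-1$ further cuts make it empty.

The function $t\mapsto(t+s_1)^p-t^p$ is nondecreasing for $t\ge0$. Hence
\[
(s_1+s_2)^p-s_2^p\ \ge\ (2s_1)^p-s_1^p\ =\ L_Ws_1^p .
\]
The total number of cuts is therefore at most $L_Ws_1^p+s_2^p-1\le s^p-1$.

For (ii), note that $T$ refutes $\{x\in Q:\ip{c}{x}\ge\gamma+1\}$. Apply (i) to this set, and then apply Theorem \ref{thm:deduction}.
\end{proof}

By Example \ref{ex:bc}, part (i) covers branch-and-cut proofs for (MICP) that use CG cuts and split cuts in the integer variables. Part (ii) covers cuts from multi-term disjunctions. For instance, a cut from $t$ simultaneous splits costs at most $L_W(L_W+1)^t$ CG cuts.

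\begin{remark}
For convex $Q$, the dependence on $W$ in part (i) can be removed. Dadush and Tiwari \cite[Theorem 1.1]{DT} proved the following: if a compact convex set in the $\ell_1$-ball of integer radius $\rho$ about the origin is refuted by a branching tree with $s$ leaves, then it is refuted by one with $O(ns)$ leaves and coefficients at most $(2n\rho)^{O(n^2)}$. Taking $\rho=nU$, we obtain a CG refutation of length $(2nU)^{O(\log(2ns))}$, whatever the coefficients of the original tree. \epr
\end{remark}

\subsection{Connections to Proof Complexity}

So far we have counted cuts, and the multiplier $M$ in Lemma \ref{lem:lift} may be very large. For polytopes this causes no difficulty, by an argument of Cook, Coullard and Tur\'an \cite{CCT} which we repeat below.

\begin{corollary}\label{cor:SP}
Let $Q\subseteq[0,1]^n$ be a polytope given by a system of integer inequalities, and let $T$ be a branching tree that refutes $Q$. Suppose that the system and the tree have total encoding length at most $S$. Then $Q$ has a CG refutation whose encoding length, including the linear programming multipliers that certify each step, is $S^{O(\log S)}$. That is, Cutting Planes quasi-polynomially simulates Stabbing Planes.
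\end{corollary}
\begin{proof}
We have $n,s,\log_2W\le S$. So Theorem \ref{thm:branch} gives a CG refutation of length $m=S^{O(\log S)}$. We replace its cuts one at a time, keeping the current polytope inside the corresponding set of the original refutation.

Let the current polytope be $\{x:Dx\le f\}$, with $D$ and $f$ integral. If it is empty, we stop. Otherwise the next cut $(a;b)$ is a CG cut for it. By linear programming duality there is a basic solution $u\ge0$ of $D^Tu=a$ with $\ip{u}{f}<b+1$. It has at most $n$ nonzero entries. Put $v:=u-\lfloor u\rfloor$. Then $D^Tv$ is integral, and $(D^Tv;\lfloor\ip{v}{f}\rfloor)$ is a CG cut. Adding to it the combination of $Dx\le f$ with multipliers $\lfloor u\rfloor$ gives $\ip{a}{x}\le\lfloor\ip{u}{f}\rfloor\le b$. We use this new cut in place of $(a;b)$.

The entries of $v$ lie in $[0,1)$, so the largest absolute value in the system grows by a factor of at most $n+1$ per cut. The denominators of $v$ divide a subdeterminant of $D$. Hence all cuts and multipliers have encoding length polynomial in $m$ and $S$. The same is true of a Farkas certificate for the final empty system.
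\end{proof}

The same argument, combined with Corollary \ref{cor:split}, shows that Cutting Planes polynomially simulates refutations by rational split cuts over the unit cube.

\subsection{The Role of the Bounds on the Variables}

The quantity $L_W$ is logarithmic in $W$ but linear in $U$. We show that $U$ cannot be replaced by a power of $\log U$, even for refutations of polytopes with few facets. Our example is a rescaled, pure integer version of a mixed integer example in \cite{DT}. The final counting step follows \cite{CCH,DT}.

For a positive integer $B$, let
\[
Q_B:=\Big\{(x,y)\in[0,1]^n\times\bR^n:~y_i\le2B\min\{x_i,1-x_i\}\mbox{ for all }i,~~\sum_{i=1}^ny_i\ge1\Big\}.
\]
We regard all $2n$ variables as integer variables. This polytope lies in an integer translate of $[0,nB]^{2n}$.

\begin{proposition}\label{prop:separation}
The polytope $Q_B$ is made empty by $n$ split cuts, and it is refuted by a branching tree with $2n+1$ leaves that branches only on single variables. Every CG refutation of $Q_B$ has length at least $\min\{B,2^n\}/(n+1)-1$.
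\end{proposition}
\begin{proof}
The inequality $y_i\le0$ is a split cut for the disjunction $x_i\le0$ or $x_i\ge1$. These $n$ cuts contradict $\sum_iy_i\ge1$. Example \ref{ex:bc} turns them into the required tree.

Now consider a CG refutation of length $m$. We may assume $(n+1)m+1\le B$, since otherwise the bound holds. For $t=0,\ldots,m$, let
\[
K_t:=\Big\{(x,y)\in[0,1]^n\times\bR^n:~y_i\le2B\min\{x_i,1-x_i\}-t\mbox{ for all }i,~~\sum_iy_i\ge1+t\Big\}.
\]
Also let
\[
R:=\{x\in[0,1]^n:~\|x-v\|_1\ge1/2\mbox{ for all }v\in\{0,1\}^n\}.
\]
On the cube, each of these $2^n$ constraints is linear; we call it the constraint of $v$. Every $x\in R$ satisfies $\sum_i\min\{x_i,1-x_i\}\ge1/2$. Since $B-nt\ge1+t$, every $x\in R$ extends to a point of $K_t$. Let $R_t$ be the set of points of $R$ that satisfy those of the first $t$ cuts which do not involve $y$.

We claim that every $(x,y)\in K_t$ with $x\in R_t$ satisfies the first $t$ cuts, and that the cuts not involving $y$ form a CG derivation from $R$. The first assertion is trivial for $t=0$. Assume it for $t$, and let the next cut be $\ip{a}{x}+\ip{a'}{y}\le b$. Note that $K_{t+1}\subseteq K_t$.
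\begin{itemize}
\item[(i)] Suppose $a'=0$. Every $x\in R_t$ extends to a point of $K_t$, and that point survives the first $t$ cuts. So $\ip{a}{x}<b+1$ on $R_t$, and the cut is a CG cut for $R_t$. Points with $x\in R_{t+1}$ satisfy it by definition.
\item[(ii)] Suppose $a'_i\ne0$ for some $i$. If $(x,y)\in K_{t+1}$ and $x\in R_t$, then both points $(x,y\pm e^i)$ lie in $K_t$ and survive the first $t$ cuts. Hence $\ip{a}{x}+\ip{a'}{y}+|a'_i|<b+1$, and $(x,y)$ satisfies the cut.
\end{itemize}
This proves the claim. No point survives all $m$ cuts, so $R_m=\emptyset$. Thus $R$ has a CG refutation of length at most $m$.

For each cut $(a;b)$ of this refutation, the constraints of $R$, the earlier cuts and the inequality $\ip{a}{x}\ge b+1$ have no common solution. By Helly's theorem, some $n+1$ or fewer of them already have none. Fix such a subsystem for each cut, and one for the final empty set. If $(n+1)(m+1)<2^n$, then there is $v\in\{0,1\}^n$ whose constraint occurs in none of these subsystems. The point $v$ satisfies all the other constraints of $R$. By induction it satisfies $\ip{a}{v}<b+1$, and hence $\ip{a}{v}\le b$, for each cut in turn. So it satisfies the final subsystem, which is a contradiction. Therefore $(n+1)(m+1)\ge2^n$.
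\end{proof}

With $B=2^n$, the polytope $Q_B$ has encoding length polynomial in $n$. So for general integer variables, branching and split cuts can be exponentially stronger than CG cuts. By Theorem \ref{thm:branch} and Corollary \ref{cor:split}, such a gap cannot occur when the ranges of the variables are polynomially bounded.

\begin{remark}
Suppose instead that $y$ is continuous, as in \cite{DT}. The projection of $Q_B$ onto $x$ contains $R$, so refuting it takes at least $2^n/(n+1)-1$ CG cuts. The $n$ split cuts $y_i\le0$ are still valid. This is why our simulations are restricted to cuts in the integer variables. \epr
\end{remark}

\section{Conclusions and Further Research}

We introduced ladders and showed that every integer inequality has one of length $O(Un^2+\log W)$. For binary programs over any regular cone, it follows that $O(n^2)$ rounds of CG cuts give the integer hull, and this order is optimal. It also follows that CG cuts reproduce split cuts at polynomial cost and branch-and-cut proofs at quasi-polynomial cost. These results concern the existence of short derivations and do not say how to find them efficiently. The following questions remain open.
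\begin{itemize}
\item \textit{[Polynomial simulation]} Our simulation of general branching is quasi-polynomial, because Theorem \ref{thm:deduction} lifts a separate copy of the same refutation at each rung. We do not know whether these copies can be shared, or whether a superpolynomial gap exists over the unit cube.
\item \textit{[The leading constant]} We have not tried to optimize the constant $22$ in Theorem \ref{thm:rank}. Does the largest rank in $[0,1]^n$, divided by $n^2$, tend to a limit?
\item \textit{[Computing short ladders]} The ladder of Proposition \ref{prop:binary} is explicit, whereas the one in Theorem \ref{thm:ladder} requires optimal simultaneous approximations. Can a ladder of length $O(n^2+\log W)$ for the unit cube be found in polynomial time?
\item \textit{[Nonlinear cuts]} We have compared linear cuts only. A single conic cut, such as those in \cite{KK,KKY}, can stand for infinitely many linear ones. It would be interesting to know when derivations that use conic cuts of bounded size can be simulated by CG cuts.
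\end{itemize}

\end{document}
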